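\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\e}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\ov}{\overline}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\title[The widths of Saffman--Taylor fingers]{Viscous fingering with surface tension:\\ the widths of Saffman--Taylor fingers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study steady symmetric fingers for the two-phase Muskat problem with surface tension in a channel. We prove that every finger occupies more than half of the channel, whatever the surface tension, and that every relative width in $(1/2,1)$ occurs. The fingers we construct are convex and form a connected set which joins an elastica to the Saffman--Taylor finger of width $1/2$. Along this set the width exceeds $1/2$ by an amount comparable to the power $2/3$ of the surface tension. The proofs rest on sign properties of the holomorphic continuation of the unit normal, and they use neither exponential asymptotics nor numerical computation.
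\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

When a fluid in a Hele-Shaw channel, or in a strip of porous medium, is displaced by a less viscous one, the front does not stay flat. Saffman and Taylor \cite{ST} observed that a single finger forms and travels without change of shape, and that its width approaches one half of that of the channel as the speed increases. Such a finger is a traveling wave of the Muskat problem with surface tension.

Let $\Sigma:=\{z=x+iy:|y|<1\}$ be the channel. In the moving frame the displacing fluid fills the set $\{|y|<\lambda,\ x<f(y)\}$. Here $\lambda\in(0,1)$ is the \emph{width}, and $f$ is a smooth even function with $f(y)\to-\infty$ for $|y|\to\lambda$. We write $\Gamma$ for the interface $\{x=f(y)\}$ and $\Omega\subset\Sigma$ for the region filled by the displaced fluid. Let $\ell$ be the arclength on $\Gamma$, increasing with $y$, let $e^{i\vt}$, $|\vt|<\pi/2$, be the unit normal pointing into $\Omega$, and let $K=\vt_\ell$ be the curvature. The problem is to find $\lambda$, $f$, and a holomorphic function $v$ on $\Omega$, smooth up to the boundary and with $v(\ov z)=\ov{v(z)}$, such that
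\begin{equation}\label{P}
\left\{
\begin{array}{ll}
v=iqe^{-i\vt},\quad\text{where } q=\sin\vt+\sigma K_\ell, &\text{on }\Gamma,\\[0.5ex]
\im v=0&\text{for }|y|=1,\\[0.5ex]
v\to1&\text{for }x\to-\infty,\\[0.5ex]
v\to1-\lambda&\text{for }x\to+\infty.
\end{array}\right.
\end{equation}
The limits are uniform in $y$, and $\sigma>0$ is a dimensionless surface tension. We call a solution of \eqref{P} a \emph{finger}. In Section~\ref{S2} we derive \eqref{P} for fluids of arbitrary viscosities and densities.

Matioc \cite{M} showed that the Muskat problem with surface tension is parabolic and locally well-posed also in the regime where the Rayleigh--Taylor condition fails. This is the regime of viscous fingering, and its classical question is which fingers exist. For $\sigma=0$ there is an explicit solution of every width \cite{ST}, namely
\begin{equation}\label{STf}
f(y)=\frac{2(1-\lambda)}{\pi}\log\cos\frac{\pi y}{2\lambda},\qquad 0<\lambda<1.
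\end{equation}
The selection problem is to explain why $\lambda=1/2$ is distinguished. McLean and Saffman \cite{MS} computed a branch of fingers with $\sigma>0$ on which $\lambda>1/2$, and $\lambda\to1/2$ for $\sigma\to0$. Further branches were computed in \cite{VB}, and they contain nonconvex fingers \cite{GMM}. Formal asymptotics beyond all orders \cite{Ch,CD,HL,Sh,T} predict that $\lambda-1/2$ is of order $\sigma^{2/3}$. For the formal limit $\lambda\to1$ see \cite{DH}.

There are few rigorous results. Su \cite{Su} obtained a finger for fixed positive surface tension by a homotopy argument which, to our knowledge, does not locate its width. Tanveer and Xie \cite{TX} excluded fingers of a fixed width $\lambda<1/2$ when $\sigma$ is sufficiently small, in a class of solutions that are close to \eqref{STf} and satisfy decay conditions. Xie and Tanveer \cite{XT} proved, for small $\sigma$ and $\lambda\geq1/2$ close to $1/2$, that the existence of such solutions is governed by the vanishing of a Stokes constant. For the zeros of this constant they relied on earlier numerical and asymptotic calculations. A result of the same kind for kinetic undercooling is given in \cite{X}.

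Our first goal is to prove the lower bound on the width without any smallness, closeness, or convexity assumption.

\begin{thm}[Nonexistence of narrow fingers]\label{T1}
Let $\sigma>0$. Then every finger has width $\lambda>1/2$.
\end{thm}

Our second goal is to construct a global branch with the behavior found by McLean and Saffman. We set
\[
\kappa:=\frac{\pi^2\sigma}{4(1-\lambda)^2},\qquad \sigma_*:=2\Big(\int_0^{\pi/2}\sqrt{\sin\theta}\,d\theta\Big)^{-2}\approx1.39.
\]

\begin{thm}[The global branch]\label{T2}
There is a connected\footnote{The topology is specified in Section~\ref{S5}. Both $\lambda$ and $\sigma$ are continuous in it.} set $\mathcal C$ of fingers with $K>0$ and $f(0)=0$ on which $\kappa$ takes every value in $(0,\infty)$. It has the following properties.
\begin{itemize}
\item[$(i)$] There is a constant $c>0$ such that every finger in $\mathcal C$ satisfies
\[
c\,\sigma^{2/3}\leq 2\lambda-1\leq 3(\pi^2\sigma)^{2/3}+60\pi^2\sigma.
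\]
\item[$(ii)$] If $\kappa\to0$ in $\mathcal C$, then $\sigma\to0$, $\lambda\to1/2$, and $f(y)\to\pi^{-1}\log\cos\pi y$ locally uniformly on $(-1/2,1/2)$.
\item[$(iii)$] If $\kappa\to\infty$ in $\mathcal C$, then $\sigma\to\sigma_*$, $\lambda\to1$, and $\sup_\Gamma|\sigma K^2-2\cos\vt|\to0$.
\end{itemize}
\end{thm}

The equation $\sigma_*K^2=2\cos\vt$ describes an elastica tangent to the walls, which also arises as the limit of the periodic equilibria in \cite{EEM}.

To state the result in physical terms, let $k$ be the permeability, $g$ the gravity, $\gamma>0$ the surface tension, and $V$ the velocity far ahead of the finger. Let $\mu_\pm$ and $\rho_\pm$ be the viscosities and densities, the fluid $-$ being in the finger. As in \cite{M} we set
\[
\Theta:=g(\rho_--\rho_+)+\frac{\mu_--\mu_+}{k}V.
\]

\begin{cor}[Selection of the width]\label{C1}
\begin{itemize}
\item[$(a)$] A finger of width $\lambda\in(0,1)$ exists for some $\sigma>0$ if and only if $\lambda>1/2$.
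\item[$(b)$] Let $\Theta<0$. The speed $U$ of every traveling finger of the Muskat problem in $\Sigma$ satisfies $U-V<k|\Theta|/(\mu_-+\mu_+)$. For each $\gamma\in(0,\sigma_*|\Theta|)$ there is a strictly convex traveling finger for which $\lambda-1/2$ is comparable to $(\gamma/|\Theta|)^{2/3}$, with constants depending only on $\mu_-/\mu_+$.
\end{itemize}
\end{cor}

The proofs use the holomorphic continuation $u$ of the normal $e^{i\vt}$ into $\Omega$. It solves
\[
2\sigma u''+u^{-2}=1-2v.
\]
Turning the interface condition into an ordinary differential equation in the complex plane is the basis of the formal theory \cite{CD,KS,T}, and $-u^{-2}$ is the derivative of the Schwarz function, whose use in Hele-Shaw flow is reviewed in \cite{Ho}. For a local model of crystal growth, Amick and McLeod \cite{AM} proved nonexistence by complex continuation. The new ingredient here is a Riccati variable $\Phi$ whose imaginary part has a sign on the channel wall. If $\lambda\leq1/2$, this sign is incompatible with the behavior of $u$ along the lines parallel to the wall. The same variable shows that the property ``$\im u>0$ for $y>0$'' is preserved, together with convexity, along continua of fingers. This property singles out our branch and gives the exponent $2/3$.

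We consider only symmetric graphs, and we make no claim about uniqueness or stability. The lower bound $c\sigma^{2/3}$ is proved for the fingers we construct. For general fingers we prove the strict inequality of Theorem~\ref{T1}.

\section{The governing equations and the equation for the normal}\label{S2}

Let $\mathbf e:=(1,0)$, and let gravity act in the direction $-\mathbf e$. The Muskat problem reads
\[
\operatorname{div}\mathbf v_\pm=0,\qquad \mathbf v_\pm=-\frac{k}{\mu_\pm}(\nabla p_\pm+\rho_\pm g\mathbf e).
\]
The walls are impermeable, the interface moves with the normal velocity of both fluids, and $p_--p_+=\gamma K$ on it. A \emph{traveling finger} is a symmetric solution with interface $\Gamma+Ut\mathbf e$, where $U>V$, whose velocities are stationary in the moving frame, bounded, and smooth up to the boundary. We require that $\mathbf v_+\to V\mathbf e$ for $x\to\infty$ and that $\mathbf v_+$ has a limit for $x\to-\infty$.

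\begin{prop}[Equivalence of the formulations]\label{PE}
Traveling fingers exist only if $\Theta<0$. In this case they correspond to the solutions of \eqref{P} with
\begin{equation}\label{phys}
\sigma=\frac{\gamma}{|\Theta|}\,\frac{\lambda\mu_++(1-\lambda)\mu_-}{\mu_+},\qquad
U=V+\frac{(1-\lambda)k|\Theta|}{\lambda\mu_++(1-\lambda)\mu_-}.
\end{equation}
\end{prop}

\begin{proof}
The stream function of $\mathbf v_--U\mathbf e$ is bounded, harmonic, and constant on $\Gamma$. Hence $\mathbf v_-=U\mathbf e$. We have $\mathbf v_+-U\mathbf e=\nabla\varphi$ with $\varphi=-k(p_++\rho_+gx)/\mu_+-Ux$, and the pressure condition becomes
\[
\varphi_\ell=U_*\sin\vt+\frac{k\gamma}{\mu_+}K_\ell,\qquad \mu_+U_*:=-k\Theta+(\mu_+-\mu_-)(U-V).
\]
By conservation of mass, $\nabla\varphi\to-\mathbf e\,(U-V)/(1-\lambda)$ for $x\to-\infty$. Since $\nabla\varphi$ is tangent to $\Gamma$, it follows that $\vt\to\pi/2$ for $\ell\to\infty$. Then $\vt_{\ell\ell}$ has a limit, which must be zero. Thus $U_*=(U-V)/(1-\lambda)>0$ and $(\lambda\mu_++(1-\lambda)\mu_-)U_*=-k\Theta$. The function $v:=-(\varphi_x-i\varphi_y)/U_*$ solves \eqref{P} with $\sigma=k\gamma/(\mu_+U_*)$. All steps can be reversed.
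\end{proof}

Given a finger, we set
\[
h:=1-2v,\qquad a:=2\lambda-1,\qquad \e:=1-\lambda,
\]
and $D:=\Omega\cap\{y>0\}$, $\Gamma_+:=\Gamma\cap\{y>0\}$. By the \emph{wall} we mean the line $y=1$, and by the \emph{axis} the half-line $[f(0),\infty)$. The function $h$ is real on both and extends across the wall by reflection.

\begin{lemma}\label{L:h}
We have $\im h<0$ on $D\cup\Gamma_+$. On the wall $h$ increases strictly from $-1$ to $a$, and on the axis it decreases strictly from $1$ to $a$. Moreover, $|h-a|+|h'|=O(e^{-\pi x})$ for $x\to\infty$, and $(\vt,K)\to(\pi/2,0)$ for $\ell\to\infty$.
\end{lemma}

\begin{proof}
The stream function $\psi:=\im\int_{f(0)}^zv$ is bounded, vanishes on $\Gamma$ and on the axis, and equals $\e$ on the wall. Hence $0<\psi<\e$ in $D$. Its normal derivative on $\Gamma_+$ is $q$, so $q>0$ there by Hopf's lemma. Thus $\im v=q\cos\vt>0$ on $\Gamma_+$. The maximum principle and Hopf's lemma give the first two assertions. For large $x$, reflection shows that $h$ is a bounded holomorphic function of $e^{-\pi z}$, which gives the decay. Finally, $v\to1$ implies $q\to1$ and $\vt\to\pi/2$. As $K_\ell$ is bounded, $K\to0$.
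\end{proof}

By a solution of
\begin{equation}\label{ODE}
2\sigma u''+u^{-2}=h
\end{equation}
on a region we mean a zero-free solution which is holomorphic in the interior and $C^2$ up to the boundary. A local solution can be continued along any path as long as it stays away from zero. Nearby paths give the same germs.

\begin{lemma}\label{L:u}
For some $x_0>0$, there is a solution $u$ of \eqref{ODE} on the union of $\ov\Omega\cap\{x\leq-x_0\}$ and a neighborhood of $\Gamma$ in $\ov\Omega$ such that $(u,u')=(e^{i\vt},K)$ on $\Gamma$. It satisfies $u(\ov z)=\ov{u(z)}$, and $(u,u')\to(i,0)$ for $x\to-\infty$ in $\ov D$.
\end{lemma}

\begin{proof}
On $\Gamma$ we have $z_\ell=ie^{i\vt}$ and $vz_\ell=-q$. Therefore
\[
(e^{i\vt})_\ell=Kz_\ell,\qquad 2\sigma K_\ell=2(q-\sin\vt)=(h-e^{-2i\vt})z_\ell.
\]
Thus $(e^{i\vt},K)$ solves the first order system associated with \eqref{ODE} along $\Gamma$. Picard iteration gives a solution with these data in a one-sided neighborhood of any point of $\Gamma$, and the local solutions agree by uniqueness. For $x\to-\infty$ the data on $\Gamma_+$ tend to $(i,0)$, which is an equilibrium of \eqref{ODE} for $h=-1$. By continuous dependence, we may integrate along the vertical segments from $\Gamma_+$ to the wall.
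\end{proof}

We use the same letter $u=\xi+i\eta$ for continuations of this solution. With the continuous branch of $u^{1/2}$ that equals $e^{i\vt/2}$ on $\Gamma$, we define
\[
\Phi=\phi_1+i\phi_2:=\sqrt\sigma\,\frac{u'}{u^{1/2}}-\frac1u,\qquad E:=\sigma u'^2-\frac1u-hu,\qquad Z:=\frac{2\sqrt\sigma}3(u^{3/2})'.
\]
Direct computation gives
\begin{gather}
2\Phi'=(\sigma u)^{-1/2}(h-\Phi^2),\label{Ric}\\
E'=-h'u,\qquad E=2\Phi+u(\Phi^2-h),\qquad Z=1+u\Phi,\qquad Z^2=1+Eu+hu^2.\label{EZ}
\end{gather}
We write $(\sigma u)^{-1/2}=c_1-ic_2$, so that $c_1,c_2\geq0$ when $0\leq\arg u\leq\pi$. On the wall $h$ is real, and there
\begin{equation}\label{wall}
\sigma\eta''=\frac{\xi}{|u|^4}\,\eta,\qquad \phi_2'=-c_1\phi_1\phi_2+\frac{c_2}2(\phi_1^2-\phi_2^2-h),\qquad \Phi(-\infty)=i.
\end{equation}

\section{On the nonexistence of narrow fingers}\label{S3}

\noindent{\bf The Riccati equation on the wall.} The value $1/2$ enters through the following lemma, because $h<0$ on the whole wall exactly when $\lambda\leq1/2$.

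\begin{lemma}\label{L:wall}
Suppose that $u$ continues along the part $x<x_1$ of the wall, with $\eta>0$. On this part the following holds.
\begin{itemize}
\item[$(i)$] If $\lambda\leq1/2$, then $\phi_2>0$ and $\phi_2'\geq-2|\sigma u|^{-1/2}|\Phi|\phi_2$.
\item[$(ii)$] For any $\lambda$, if $\phi_2>0$ throughout, then $|\Phi|\leq1$.
\end{itemize}
\end{lemma}

\begin{proof}
If $h<0$, then $\phi_2'\geq-(c_1\phi_1+c_2\phi_2/2)\phi_2$ by \eqref{wall}. This gives $(i)$. For $(ii)$ let
\[
P:=\frac{|\Phi|^2-h}{\phi_2}+h-1=\frac{\phi_1^2+(\phi_2-1)(\phi_2+h)}{\phi_2}.
\]
From \eqref{Ric} we get $(|\Phi|^2)'=c_1\phi_1(h-|\Phi|^2)-c_2\phi_2(h+|\Phi|^2)$. Together with \eqref{wall} this yields
\[
P'=-\frac{c_2|h-\Phi^2|^2}{2\phi_2^2}+h'\Big(1-\frac1{\phi_2}\Big)\leq h'\Big(1-\frac1{\phi_2}\Big)\leq\frac{h'P_+}{1+h},
\]
where $P_+=\max\{P,0\}$. Hence $P_+/(1+h)$ is nonincreasing. Since $P\to0$ and $\phi_2\to1$ for $x\to-\infty$, the first inequality shows that this quotient tends to $0$ there. Thus $P\leq0$. The second formula for $P$ now gives $\phi_2\leq1$, and the first gives $|\Phi|^2\leq(1-h)\phi_2+h\leq1$.
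\end{proof}

\noindent{\bf Continuation along horizontal lines.} Let $y_0\in[0,\lambda)$ be the largest zero of $f'$, and let $L_y:=\{z\in\ov\Omega:\im z=y\}$. For $y\in(y_0,1]$ we have $\eta>0$ on an initial part of $L_y$, provided that $x_0$ is large. We continue $u$ to the right along $L_y$ as long as it exists with $\eta>0$, and we denote by $e(y)\leq\infty$ the abscissa at which this stops. If $y_0=0$, we define $e(0)$ in the same way with the condition $u>0$, since $u$ is real on the axis. The continuations may be started at $x=\max\{f(y),-x_0\}$, where $f:=-\infty$ on $[\lambda,1]$. The starting points and the data are then bounded and continuous in $y$.

\begin{lemma}\label{L:end}
If $e(y)<\infty$, then the end $z_1:=e(y)+iy$ is of one of two kinds.
\begin{itemize}
\item[$(i)$] Regular end: $u$ continues beyond $z_1$, with $u(z_1)\in\R\setminus\{0\}$ and $\im u'(z_1)<0$.
\item[$(ii)$] Singular end: $u$ continues to a small disc about $z_1$ slit along $z_1+[0,\infty)$, and
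\[
u(z)=e^{i\chi}\Big(\frac{3(z_1-z)}{2\sqrt\sigma}\Big)^{2/3}(1+o(1))\quad\text{for } z\to z_1,\qquad \chi\in\{0,2\pi/3\}.
\]
If $\chi=0$, then $|\Phi|\to\infty$ at $z_1$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $M:=1+\sup|u|$ over a compact initial piece of the continuation. By \eqref{EZ} we have $|E|\leq CM$, and $|u'|\leq C\sqrt M$ wherever $|u|\geq1$. Hence $M\leq C\sqrt M$, with $C$ independent of the piece. So $u$, $E$, and $Z$ are bounded, and $u$ has a limit at $z_1$.

If the limit is not zero, then $u$ continues beyond $z_1$. In this case $y>0$, and $\eta=0\geq\eta_x$ at $z_1$. For $y<1$ we have $2\sigma\eta_{xx}=\im h<0$ at $z_1$, so $\eta_x=0$ would contradict $\eta>0$ to the left of $z_1$. For $y=1$, the linear equation in \eqref{wall} excludes $\eta_x=0$.

If the limit is zero, then $Z\to\pm1$, and on $L_y$
\[
u^{3/2}=\pm\frac{3}{2\sqrt\sigma}(z-z_1)+O(|z-z_1|^{5/3}).
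\]
We continue from $L_y$ along small circles about $z_1$. As long as $|u|^{3/2}\leq C|z-z_1|$, the function $E$ stays bounded and $Z=\pm1+O(|z-z_1|^{2/3})$. Hence the expansion persists in the slit disc. Since $0\leq\arg u<\pi$ on $L_y$, either $\arg u\to0$ and $Z\to-1$, or $\arg u\to2\pi/3$ and $Z\to1$. In the first case $\Phi=(Z-1)/u$ is unbounded.
\end{proof}

We call an end \emph{positive} if $\arg u\to0$ along $L_y$, and \emph{negative} otherwise. Lemma~\ref{L:end} has the following consequences.
\begin{itemize}
\item[(E1)] A regular end persists, with its sign, under small changes of $y$. The function $e$ is smooth there, and $e'=-\re u'/\im u'$.
\item[(E2)] If $L_y$ has a positive singular end, then the lines slightly above it have positive regular ends close to $z_1$. If it has a negative singular end, then the lines slightly below it have negative regular ends close to $z_1$.
\end{itemize}
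Indeed, in (E2) we have $\arg u=\chi+\frac23\arg(z_1-z)+o(1)$. This passes below $0$ in the first case and above $\pi$ in the second. The lemma also shows that the singular ends form a discrete, hence countable, set. By Sard's theorem, almost every $X>\max f$ is \emph{admissible}, in the sense that it is neither the abscissa of a singular end nor a critical value of $e$.

\begin{prop}\label{P:sweep}
Let $\lambda\leq1/2$ and let $X$ be admissible. Then there is $y_1\in[y_0,1)$ such that $e>X$ on an interval $[y_1,y_1+\delta)$,
\begin{equation}\label{small}
|\Phi|^2\leq\re h\qquad\text{at } X+iy_1,
\end{equation}
and no line $L_y$ with $y>y_1$ has a positive end with $e(y)\leq X$.
\end{prop}

\begin{proof}
Let $N$ be the set of $y\in(y_0,1]$ such that either $e(y)\leq X$ and the end is positive, or $e(y)>X$ and $\phi_2(X+iy)\leq0$. At a positive regular end we have $\phi_2<0$, and at a positive singular end $\Phi$ is unbounded. Lemma~\ref{L:wall} therefore shows that $1\notin N$.

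\smallskip\noindent{\em Step 1. If $y\in(y_0,1]\setminus N$, then the heights slightly below $y$ are not in $N$.} For $e(y)>X$ this follows by continuity, and for $e(y)<X$ from (E1) and (E2). If $e(y)=X$, the end is regular and negative, and $\re u'\neq0$ there. If $\re u'>0$, then $e'(y)>0$, so the lines slightly below have negative ends before $X$. If $\re u'<0$, then $\phi_2=-\sqrt\sigma\,|u|^{-1/2}\re u'>0$ at the end, and the claim follows from (E1) and continuity.

\smallskip\noindent{\em Step 2. The choice of $y_1$.} Assume first that $N\neq\emptyset$, and let $y_1:=\sup N$. By Step 1, $y_1\in N$ and so $y_1<1$. If $e(y_1)<X$, the heights slightly above $y_1$ would lie in $N$ by (E1) and (E2). The same is true if $e(y_1)=X$, because the end is then regular and $\phi_2<0$ near it. Hence $e(y_1)>X$, and
\begin{equation}\label{cross}
\phi_2(X+iy_1)=0,\qquad e(y)>X\ \text{ and }\ \phi_2(X+iy)>0\quad\text{for $y$ slightly above $y_1$}.
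\end{equation}

Assume now that $N=\emptyset$. If $y_0>0$, then $u=1$, $\eta_x=0$, and $\eta_{xx}<0$ at $f(y_0)+iy_0$. The lines slightly above would then have positive ends near this point. So $y_0=0$, and (E2) gives $e(0)>X$. On lines close to the axis, $u$ stays close to a compact subset of $(0,\infty)$ up to $x=X$, so they have no negative end there. Since $N=\emptyset$, we obtain \eqref{cross} with $y_1:=0$.

\smallskip\noindent{\em Step 3.} By \eqref{cross}, $\Phi$ is real at $X+iy_1$, and \eqref{Ric} gives at this point
\[
0\leq2\,\partial_y\phi_2=2\re\Phi'=c_1(\re h-\Phi^2)+c_2\im h.
\]
As $c_1>0$, $c_2\geq0$, and $\im h\leq0$, this proves \eqref{small}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
If $\lambda<1/2$, then $\re h<0$ for large $x$, which contradicts \eqref{small}.

Let $\lambda=1/2$. Then $|h|+|h'|\leq Ce^{-\pi x}$ for $x\geq-x_0$. In what follows the constants do not depend on $y$ or $X$. We repeat the first step in the proof of Lemma~\ref{L:end} with $M:=\sup(1+|u|)/(1+x_0+x)$. Again $|E|\leq CM$, and $|u'|\leq C\sqrt M$ where $|u|\geq1$. It follows that $|u|\leq C(1+x_0+x)$ on every line up to its end.

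Let $X$ be large and admissible, and let $y_1$ be as in Proposition~\ref{P:sweep}. By \eqref{small} and \eqref{EZ}, we have $|E|\leq Ce^{-\pi X/2}$ and $Z=1+O(e^{-X})$ at $X+iy_1$. Integrating $E'=-h'u$ backwards gives $|E|\leq Ce^{-\pi x/2}$ on $L_{y_1}$ for $x\leq X$. Hence $Z^2=1+O(e^{-x})$. By continuity, for $x$ between a fixed large constant and $X$,
\[
Z=1+O(e^{-x}),\qquad u^{3/2}=\frac{3x}{2\sqrt\sigma}+O(1)\qquad\text{on } L_{y_1}.
\]
Since $0\leq\arg u<\pi$, the argument of $u$ is small for large $x$, and $u'$ is bounded. We may therefore integrate \eqref{ODE} vertically. For a fixed $X_1$, this continues $u$ to the rectangle $[X_1,X]\times[0,1]$, and \eqref{EZ} shows that there
\begin{equation}\label{rect}
\re u\geq1,\qquad |\Phi|=|Z-1|/|u|\leq Ce^{-x}.
\end{equation}

We claim that $e>X$ on $[y_1,1]$. Otherwise there is a smallest $y_2>y_1$ with $e(y_2)\leq X$, and the end of $L_{y_2}$ is negative. If $e(y_2)<X$, then (E1) and (E2) contradict the minimality of $y_2$. If $e(y_2)=X$, the end is regular and $u(X+iy_2)<0$. This contradicts \eqref{rect}, because the horizontal and vertical continuations agree for $y_1\leq y<y_2$.

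Thus the continuation along the wall satisfies \eqref{rect} on $[X_1,X]$. Letting $X\to\infty$, we find that $e(1)=\infty$ and that \eqref{rect} holds on the wall for all $x\geq X_1$. Lemma~\ref{L:wall}~$(i)$ gives $(\log\phi_2)'\geq-Ce^{-x}$. So $\phi_2$ is bounded away from zero, which contradicts \eqref{rect}.
\end{proof}

\section{The abstract formulation}\label{S4}

We use a form of the equations of McLean and Saffman \cite{MS}, together with a homotopy parameter $t\in[0,1]$. The finger problem corresponds to $t=1$. We always assume that $t=1$ or $\kappa\geq1$. Let
\[
X_\beta:=e^{-\beta\tau}H^2(0,\infty),\qquad Y_\beta:=e^{-\beta\tau}L_2(0,\infty),\qquad G(\tau):=-\frac1\pi\log(1-e^{-2|\tau|})>0.
\]
Given $\theta\in X_\beta$ with $\theta(0)=\pi/2$, let $\vt$ be the odd function on $\R$ which equals $\pi/2-\theta$ on $[0,\infty)$. For $\tau\geq0$ we set
\begin{gather*}
r:=\frac2\pi\int_\tau^\infty\theta,\qquad b:=G*\vt'+\log(1+e^{-2\tau}),\qquad w:=r-tb,\\
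T:=1-t+t\tanh\tau,\qquad q:=Te^{-w},\qquad J:=-e^{-w}\theta'.
\end{gather*}
A \emph{solution} is a function $\theta$ which belongs to $X_\beta$ for some $\beta>0$ and satisfies
\begin{equation}\label{AE}
-\kappa J'=e^w\cos\theta-T,\qquad\theta(0)=\pi/2.
\end{equation}
We call it \emph{convex} if $\theta'\leq0$, and \emph{strictly convex} if $\theta'<0$ on $[0,\infty)$. For a convex solution we have $w\leq r$ and
\begin{equation}\label{en}
\Big(\frac\kappa2J^2-\sin\theta\Big)'=-q\theta'\geq0,\qquad\text{hence}\qquad\kappa J^2\leq2\sin\theta.
\end{equation}

\begin{lemma}\label{L:conf}
For $t=1$, every solution with $0<\theta\leq\pi/2$ defines a finger with $f(0)=0$ and
\begin{equation}\label{par}
\e=\exp\Big(-\frac2\pi\int_0^\infty\theta\tanh\tau\,d\tau\Big),\qquad\sigma=\frac{4\kappa\e^2}{\pi^2},\qquad K=\frac{\pi J}{2\e}.
\end{equation}
Moreover, $|v|\leq\sup q$.
\end{lemma}

\begin{proof}
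On the strip $S:=\{0<\re\zeta<\pi/2\}$ we define
\begin{equation}\label{SC}
\omega(\zeta):=\frac1\pi\int_\R\log\sin(\zeta-is)\,\vt'(s)\,ds,\qquad z_\zeta:=\frac{2\e}\pi\frac{e^\omega}{\cos\zeta},\quad z(0):=0,\qquad v:=e^{-\omega}\sin\zeta.
\end{equation}
Since $\log|\sinh s|=|s|-\log2-\pi G(s)$, we have $\omega(i\tau)=w+\log\cosh\tau+i\vt$, with $w$ extended evenly. In particular, $w$ and $\vt$ have the same local Sobolev regularity, and \eqref{AE} shows that they are smooth on $\R$. On the line $\re\zeta=\pi/2$ the functions $\omega$ and $v$ are real, and $v(\pi/2)=e^{-\omega(\pi/2)}=\e$. Also, $v\to1$ for $|\im\zeta|\to\infty$, as $\vt'$ is even.

The bounded harmonic function $\arg z_\zeta$ equals $\vt$ on $i\R$ and $\pm\pi/2$ on the half-lines $\pi/2\pm i(0,\infty)$. Hence $\re z_\zeta>0$, and $z$ is injective on the convex set $S$. Since $z+\frac2\pi\log(\pi/2-\zeta)$ is holomorphic at $\pi/2$ and real on the real axis, the half-lines are mapped onto the lines $y=\pm1$. The line $i\R$ is mapped onto a graph $\Gamma$ with normal $e^{i\vt}$ and $\ell_\tau=2\e e^w/\pi$. Its width is $1-\e$, because $z_\zeta\to\pm2i\e/\pi$ for $\im\zeta\to\pm\infty$. On $\Gamma_+$ we have $v=iqe^{-i\vt}$, and \eqref{AE} becomes $q=\sin\vt+\sigma K_\ell$. The bound on $|v|$ follows from the maximum principle, after reflection across $\re\zeta=\pi/2$.
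\end{proof}

For a convex finger, \eqref{en} and $\int_0^\lambda K\,dy=1$ give
\begin{equation}\label{Kb}
\sigma K^2\leq2\cos\vt,\qquad \sigma\leq2.
\end{equation}

\noindent{\bf The fixed point equation.} We write the equation in \eqref{AE} as
\begin{equation}\label{Q}
-\kappa\theta''+w+Q=0,\qquad Q:=\kappa w'\theta'+e^{2w}\cos\theta-e^wT-w.
\end{equation}
For bounded $w$ we have $|Q|\leq C(|w'\theta'|+w^2+\theta^2+e^{-2\tau})$. The linear part at infinity is
\[
\cL\theta:=-\kappa\theta''+\frac2\pi\int_\tau^\infty\theta+t\,G*\theta'.
\]
For $|\re\alpha|<2$, expanding the logarithm gives
\[
\int_\R G(s)e^{\alpha s}\,ds=\frac4\pi\sum_{n\geq1}\frac1{4n^2-\alpha^2}=\frac1\alpha\Big(\frac2{\pi\alpha}-\cot\frac{\pi\alpha}2\Big).
\]
Thus convolution with $G$ gains one derivative, and $\theta\mapsto w$ is a bounded affine map in $X_\beta$ for $0<\beta<2$. Under the transform $\theta\mapsto\int_\R e^{\alpha\tau}\theta\,d\tau$, the operator $\cL$ becomes multiplication by
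\[
m(\alpha)=t\cot\frac{\pi\alpha}2+(1-t)\frac2{\pi\alpha}-\kappa\alpha^2,\qquad0<\re\alpha<2.
\]
The sign of $\im m$ is opposite to that of $\im\alpha$. On $(0,2)$ we have $m'<0$, $m(0+)=\infty$, and $m(1)<0$. So $m$ has exactly one zero $\alpha_1$ in this strip. It is simple and lies in $(0,1)$.

For $(\kappa,t)$ in a compact set we fix $\beta\in(0,\alpha_1)$ so small that $\re m(\beta+is)\geq c(1+s^2)$ for $s\in\R$. This is possible because $\cot(\pi\alpha/2)$ and $1/\alpha$ have positive real parts on this line, which are at least $c/\beta$ for $|s|\leq2\beta$. By the Lax--Milgram lemma, $\cL$ is an isomorphism from $\{\theta\in X_\beta:\theta(0)=0\}$ onto $Y_\beta$, functions being extended by zero to $\tau<0$. With $\theta_*:=\frac\pi2e^{-3\tau}$, problem \eqref{AE} takes the form
\begin{equation}\label{FP}
\theta-\theta_*+\cL^{-1}\mathcal N(\theta)=0,\qquad\mathcal N(\theta)=Q+t\int_0^\infty G(\tau+s)\theta'(s)\,ds+\mathcal N_0,
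\end{equation}
where $\mathcal N_0\in Y_\beta$ does not depend on $\theta$. The integral operator is Hilbert--Schmidt, and $X_\beta$ embeds compactly into $C^1$ with weight $e^{3\beta\tau/4}$. Hence $\mathcal N$ is $C^1$ and completely continuous, jointly with the parameters.

A compact and relatively open subset of the solution set therefore has a Leray--Schauder index. We use two standard facts \cite{De}. A nondegenerate solution has index $\pm1$. If a set is compact and relatively open in the solution set over a compact interval of parameters, then all its fibers have the same index.

\medskip\noindent{\bf The tail of the finger.}

\begin{lemma}\label{L:tail}
For each solution there are $A\in\R$ and $\beta'>\alpha_1$ with $\theta-Ae^{-\alpha_1\tau}\in X_{\beta'}$. Moreover:
\begin{itemize}
\item[$(i)$] If $A=0$, then $\theta\in X_{\beta'}$ for all $\beta'<2$.
\item[$(ii)$] If $t=1$ and $\theta\geq0$, then $A>0$.
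\item[$(iii)$] If $\theta$ is strictly convex and $A>0$, then all solutions close to $\theta$ in $X_\beta$, with nearby parameters, are strictly convex.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\theta\in X_{\beta_0}$, and let $\tilde\theta$ be obtained by cutting off $\theta$ smoothly near $\tau=0$ and extending it by zero. The function $\cL\tilde\theta$ is bounded for $\tau\to-\infty$. By \eqref{Q}, $e^{\beta_1\tau}\cL\tilde\theta\in L_2(\R)$ for $0<\beta_1<\min\{2\beta_0,2\}$. We divide its transform by $m$ and shift the line of inversion to $\re\alpha=\beta_1\neq\alpha_1$. This gives $\theta\in X_{\beta_1}$, up to a residue $Ae^{-\alpha_1\tau}$ if the line crosses $\alpha_1$. Finitely many such steps prove the expansion and $(i)$. Each step is continuous in $(\kappa,t,\theta)$. So $A$ is continuous on the solution set, and the remainder is locally bounded in $X_{\beta'}$. Together with convergence in $C^1$ on compact intervals, this gives $(iii)$.

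In case $(ii)$ we have $A\geq0$. Suppose that $A=0$. If $\theta_o$ is the odd extension of $\theta$, then $\theta_o'=\pi\delta_0-\vt'$. Hence the even extension of $-\log q$ equals $\frac2\pi\int_\tau^\infty\theta_o+G*\theta_o'$. For $0<\alpha<2$ it follows that
\[
\int_0^\infty(\kappa\theta''+\log q)\cosh\alpha\tau\,d\tau=-\kappa\theta'(0)+\int_0^\infty\Big(\kappa\alpha^2\cosh\alpha\tau-\cot\frac{\pi\alpha}2\,\sinh\alpha\tau\Big)\theta\,d\tau.
\]
The right-hand side tends to $+\infty$ for $\alpha\uparrow2$. On the other hand, $\kappa\theta''+\log q=Q+\log T$, and in this sum the terms that are linear in $1-T$ cancel. By $(i)$ it belongs to $Y_3$, so the left-hand side stays bounded. This is a contradiction.
\end{proof}

\begin{lemma}\label{L:comp}
A set of convex solutions is relatively compact in $X_\beta$ if its parameters lie in a compact set and $r(0)$ is bounded on it.
\end{lemma}

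\begin{proof}
All bounds and limits below are uniform on the set. Monotonicity gives $\theta\leq C/\tau$. By \eqref{en}, $J$ and $\theta'$ are bounded and tend to $0$ at infinity, and so does $b$. Integrating \eqref{AE} over $[\tau-1,\tau]$ shows that $r(\tau)\to0$. Hence $w$ is bounded and tends to $0$. Further, $\vt'$ is bounded in $L_1\cap L_\infty$, so $w'$ is bounded in $L_2$. Splitting the half-line at a large $\tau$, we obtain $\|\mathcal N(\theta)\|_{Y_\beta}\leq\delta\|\theta\|_{X_\beta}+C_\delta$ for every $\delta>0$. By \eqref{FP} the set is bounded in $X_\beta$, and then it is relatively compact.
\end{proof}

\section{The principal fingers}\label{S5}

We call a strictly convex solution with $t=1$, and its finger, \emph{principal} if $u$ continues to a solution of \eqref{ODE} on $\ov\Omega$ with
\[
\im u>0\qquad\text{for }y>0.
\]
Let $\cH$ be the set of principal pairs $(\kappa,\theta)$, with the topology of $\R\times H^2(0,\infty)$.

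\begin{lemma}\label{L:crit}
A strictly convex solution with $t=1$ is principal if there are $X,M>0$ such that:
\begin{itemize}
\item[$(i)$] $u$ continues to $\ov D\cap\{x\leq X\}$, with $\eta>0$ on the wall and $\im u'(X+i)>0$;
\item[$(ii)$] $\re u>M$ and $\re u'>0$ for $x=X$, and $\re h>M^{-2}$ for $x\geq X$.
\end{itemize}
\end{lemma}

\begin{proof}
On horizontal lines we have $\xi''>0$ for $x\geq X$ as long as $\xi>M$. Hence $u$ continues to $\ov D$ with at most quadratic growth, and $\xi>M$ for $x\geq X$. By \eqref{wall}, $\eta$ stays positive on the wall. Since $\eta>0$ on $\Gamma_+$ and $\eta=0$ on the axis, the Phragm\'en--Lindel\"of principle gives $\eta>0$ in $D$.
\end{proof}

\begin{lemma}\label{L:prin}
For a principal finger, $\re u\to\infty$ and $\re u'\to\infty$ uniformly for $x\to\infty$, and $\im u'(x+i)\to a/(2\sigma)>0$. Moreover, $|\Phi|\leq1$ in $\Omega$ and $\im\Phi\geq0$ in $D$.
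\end{lemma}

\begin{proof}
We have $a>0$ by Theorem~\ref{T1}, and $u$ increases on the axis by Hopf's lemma. If it is bounded there, then \eqref{ODE} forces $(u,u')\to(a^{-1/2},0)$. Otherwise $u''\to a/(2\sigma)$, so that $u'\sim ax/(2\sigma)$ and $u\sim ax^2/(4\sigma)$. In both cases, integration along vertical segments shows that the same holds uniformly in $y$. Thus $E'=-h'u\to0$ uniformly. As $E$ is real on the axis, $\im E(x+i)\to0$. On the wall $\im E'=-h'\eta\leq0$, and therefore $\im E\geq0$ there.

By \eqref{EZ}, we have on the wall
\[
\im E=2\phi_2(1+\xi\phi_1)+\eta(\phi_1^2-\phi_2^2-h).
\]
Inserting this into \eqref{wall} gives
\[
\phi_2'\geq-\Big(c_1\phi_1+\frac{c_2}\eta(1+\xi\phi_1)\Big)\phi_2.
\]
Hence $\phi_2>0$ on the wall, and $|\Phi|\leq1$ there by Lemma~\ref{L:wall}~$(ii)$.

In the bounded case, $\Phi\to-\sqrt a$ and $1+\xi\phi_1\to0$, while $c_1$ and $c_2/\eta$ have positive limits. Then $\phi_2$ is eventually increasing, although it is positive and tends to $0$. So the unbounded case occurs. This gives the first assertion, because $\im u'(x+i)=\int_0^1\re u''\,dy$. It also gives $\Phi\to\sqrt a<1$ for $x\to\infty$.

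On $\Gamma$ we have
\begin{equation}\label{PhiG}
|\Phi|^2=1-\sqrt\sigma K\Big(2\cos\frac\vt2-\sqrt\sigma K\Big),\qquad\im\Phi=\sin\frac\vt2\,\Big(2\cos\frac\vt2-\sqrt\sigma K\Big),
\end{equation}
and the bracket is positive by \eqref{Kb}. The function $\Phi$ is bounded and holomorphic in $\Omega$, and it is real on the axis. The maximum principle completes the proof.
\end{proof}

\noindent{\bf The upper bound for the width.} A Pick function is a holomorphic function on the upper half-plane with nonnegative imaginary part. By the Nevanlinna representation, a Pick function which extends with real values to $(0,\infty)$ is nondecreasing and concave there. One which extends with real values to $(-\infty,0)$ is nondecreasing and convex there.

\begin{prop}\label{P:up}
A principal finger satisfies $u\leq4e^{\pi x}$ on the axis, and
\[
a\leq3(\pi^2\sigma)^{2/3}+60\pi^2\sigma.
\]
\end{prop}

\begin{proof}
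As a function of $\zeta\in S$, $\log u$ is purely imaginary on $i\R$, vanishes at $0$, and satisfies $|\im\log u|<\pi$. We reflect it to the strip $|\re\zeta|<\pi/2$. The Schwarz lemma gives $\tanh(\frac14\log u)\leq\tan(\zeta/2)$ for $\zeta\in(0,\pi/2)$, and so $u\leq4/\cos^2\zeta$. By \eqref{SC} and Lemma~\ref{L:h},
\[
-\frac{2\e}\pi\log\cos\zeta=\int_0^xv\leq\e x.
\]
This proves the first claim.

The function $s:=\cosh\pi z-1$ maps $\{x>0,\ 0<y<1\}\subset D$ onto the upper half-plane, and the positive axis onto $(0,\infty)$. Hence $u$ is a concave nondecreasing function of $s\geq0$, equal to $1$ at $s=0$. Since $s+1\geq u/8$, we find at the points of the axis where $u\geq16$ that
\[
u''\leq\pi^2(s+1)u_s\leq\pi^2(u-1)\frac{s+1}s\leq\pi^2\frac{(u-1)u}{u-8}\leq\pi^2(u+14).
\]
Thus $a\leq h\leq2\pi^2\sigma(u+14)+u^{-2}$. By Lemma~\ref{L:prin}, there is a point of the axis at which $u=(\pi^2\sigma)^{-1/3}+16$. Evaluating there proves the second claim.
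\end{proof}

\noindent{\bf Persistence of the principal property.}

\begin{prop}\label{P:oc}
Over every compact interval $I\subset(0,\infty)$ of values of $\kappa$, the set $\cH$ is compact in $I\times X_\beta$ and relatively open in the set of solutions with $t=1$.
\end{prop}

\begin{proof}
If $\theta_n\to\theta$ in $X_\beta$, then \eqref{SC} shows that $\omega_n-\omega\to0$ uniformly on $\ov S$. Therefore $v_n\to v$ uniformly and $z_n-z\to0$ locally uniformly on $\ov S$. The derivatives $z_{n,\zeta}$ are bounded and converge uniformly outside any disc about $\pi/2$. We compare different fingers in the variable $\zeta$.

\smallskip\noindent{\em Step 1: Openness.} By Lemma~\ref{L:prin}, a principal finger satisfies the conditions of Lemma~\ref{L:crit} with $M=2a^{-1/2}$ and $X$ large. Nearby solutions are strictly convex by Lemma~\ref{L:tail}. Outside a small disc about $\pi/2$, the functions $u$, $1/u$, and $u'$ are bounded, and $\eta$ has a positive lower bound on the wall. We integrate \eqref{ODE} from $i\R$ along the horizontal segments of $\ov S$. Continuous dependence shows that $(u,u')$ exists and is uniformly close on this set for all nearby solutions. So they satisfy the conditions of Lemma~\ref{L:crit} as well.

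\smallskip\noindent{\em Step 2: Compactness.} Let $(\kappa_n,\theta_n)\in\cH$ with $\kappa_n\in I$. If $\e_n\to0$ along a subsequence, then $\sigma_n\to0$ and $a_n\to1$, which contradicts Proposition~\ref{P:up}. Hence $r_n(0)\leq\log(2/\e_n)$ is bounded. By Lemma~\ref{L:comp}, a subsequence converges to a convex solution $\theta$. It is positive by Lemma~\ref{L:tail}~$(ii)$, so it defines a finger. We show that this finger is principal.

Lemma~\ref{L:prin} and \eqref{EZ} give $|Z_n-1|\leq|u_n|$. The functions $u_n^{3/2}$ are therefore locally uniformly Lipschitz on the upper half of $\ov S\setminus\{\pi/2\}$, and their arguments lie in $[0,3\pi/2]$. After passing to a subsequence, $u_n$ converges locally uniformly to a function $u$ which is continuous on $\ov\Omega$, holomorphic in $\Omega$, and equal to $e^{i\vt}$ on $\Gamma$. We have $u\geq1$ on the axis, and $\eta>0$ in $D$ by the maximum principle. Hence \eqref{ODE} and $|\Phi|\leq1$ hold in $\Omega$, and $u$ continues the solution of Lemma~\ref{L:u}.

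Suppose that $u(z_1)=0$ at a point of the wall. Then $Z\to1$ at $z_1$, so the argument of $u^{3/2}(z_1+\delta e^{-i\pi/4})$ tends to $-\pi/4$ modulo $2\pi$ for $\delta\downarrow0$. This is impossible, since this argument lies in $[0,3\pi/2]$. Thus $u$ solves \eqref{ODE} on $\ov\Omega$. On the wall, $\eta$ is a nonnegative solution of the linear equation in \eqref{wall} with $\eta(-\infty)=1$. It is therefore positive.

It remains to show that $K>0$. If $K=0$ at a point of $\Gamma$, then also $K_\ell=0$, because $K\geq0$. At this point $u'=u''=0$, so $|\Phi|=1$ and $\Phi'=0$. But $|\Phi|\leq1$ in $\Omega$, and $\Phi$ is not constant, as it tends to $\pm i$ on the two sides of the finger. This contradicts Hopf's lemma.
\end{proof}

In particular, the topologies of $H^2$ and $X_\beta$ agree on the part of $\cH$ over $I$. By \eqref{par}, $\lambda$ and $\sigma$ are continuous on $\cH$.

\medskip\noindent{\bf The lower bound for the width.}

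\begin{prop}\label{P:low}
There is $c>0$ such that $a\geq c\sigma^{2/3}$ on $\cH$.
\end{prop}

\begin{proof}
Suppose that $a_n\sigma_n^{-2/3}\to0$. Then $a_n\to0$ by \eqref{Kb}. Also $\sigma_n\to0$, since otherwise Proposition~\ref{P:oc} would give a finger of width $1/2$. Choose $x_n$ with $u_n(x_n)=\sigma_n^{-1/3}$. By Proposition~\ref{P:up}, $x_n\to\infty$. The functions $\sigma_n^{1/3}u_n(x_n+\cdot\,)$ omit $(-\infty,0]$ and equal $1$ at the origin. A subsequence converges locally uniformly in $\Sigma$ to a function $\hat u$ with the same two properties. Consequently,
\[
\sigma_n^{-2/3}h_n(x_n+\cdot\,)\to\hat h:=2\hat u''+\hat u^{-2},\qquad\sigma_n^{-1/3}\Phi_n(x_n+\cdot\,)\to\hat\Phi:=\hat u'\hat u^{-1/2}-\hat u^{-1}.
\]

As a function of $s=\cosh\pi z-1$, the difference $a_n-h_n$ is a Pick function which extends to $\C\setminus[-2,0]$ by reflection and vanishes at infinity. So $h_n-a_n=\int_{[0,2]}(s+p)^{-1}d\nu_n(p)$ with a positive measure $\nu_n$. It follows that $0\leq\hat h(x)\leq Ce^{-\pi x}$ for $x\geq0$. The function $\hat u$ is nondecreasing on $\R$. It tends to infinity for $x\to\infty$, as otherwise $\hat u''$ would have a negative limit. Hence
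\[
2\hat\Phi'=\hat u^{-1/2}(\hat h-\hat\Phi^2)\leq o(e^{-\pi x})\qquad\text{for }x\to\infty.
\]
By Lemma~\ref{L:prin}, $\hat\Phi$ is a Pick function of $-e^{-\pi z}$ which is real on $(-\infty,0)$. Thus $e^{\pi x}\hat\Phi'(x)$ is nonnegative and nondecreasing, and so it vanishes identically. Then $\hat h=\hat\Phi^2$ is constant, and the constant is $0$. This gives $(\hat u^{3/2})'=3/2$ on $\R$, which contradicts $\hat u>0$.
\end{proof}

\section{Wide fingers and the global branch}\label{S6}

It remains to show that the fibers of $\cH$ have nonzero index. We do this for large $\kappa$, where the tail varies slowly and the front of the finger is close to an elastica.

\begin{lemma}\label{L:big}
If $\kappa$ is sufficiently large and $t\in[0,1]$, then every convex solution is strictly convex and satisfies $A>0$ and $e^{r(0)}\leq C\sqrt\kappa$.
\end{lemma}

\begin{proof}
{\em Step 1: A lower bound for $w$.} By \eqref{en} we have $|\theta'|\leq\sqrt{2/\kappa}\,e^r$, and $|r'|\leq1$. Fix $\tau$ and let $M:=\max\{1,e^{r(\tau)}/\sqrt\kappa\}$. Then $\vt'\leq CM$ on $[\tau-1,\tau+1]$. Since $\int\vt'=\pi$ and $\int(G-G(1/M))_+\leq C/M$, we get $G*\vt'(\tau)\leq\pi G(1/M)+C\leq\log M+C$. Hence, with an absolute constant $C_0>0$,
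\begin{equation}\label{wlow}
w\geq\min\{r,\tfrac12\log\kappa\}-C_0.
\end{equation}
Fix $R\geq1$ such that $\delta_R:=e^{C_0-R}\leq1/4$. In the rest of the proof the constants, and the threshold for $\kappa$, may depend on $R$. If $r(0)\leq R+1$, then $|\theta'|\leq C\kappa^{-1/2}$ and so $r(0)\geq c\sqrt\kappa$, which is absurd for large $\kappa$. Thus there are $0<\tau_0<\tau_1$ with $r(\tau_0)=R+1$ and $r(\tau_1)=R$.

\smallskip\noindent{\em Step 2: The tail.} Let $d:=\kappa^{1/3}$ and $\tilde r:=r+e^{-2\tau}$. For $\tau\geq\tau_0$ we have $|w|\leq C$ and $-\kappa J'\leq C\tilde r$. So $J(\tau+s)\geq J(\tau)-Cd^{-2}\tilde r(\tau)$ for $0\leq s\leq d$, and
\[
r(\tau)=\frac2\pi\int_0^\infty s\,(e^wJ)(\tau+s)\,ds\geq cd^2\big(J(\tau)-Cd^{-2}\tilde r(\tau)\big).
\]
This gives $|\theta'|\leq Cd^{-2}\tilde r$. Using $r(\tau)\geq\frac2\pi\int_0^d\theta(\tau+s)\,ds$ in the same way, we obtain $\theta\leq Cd^{-1}\tilde r$. As long as $r\geq e^{-2\tau}$, it follows that $|r'|\leq Cr/d\leq r$. By continuity,
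\[
r\geq e^{-(\tau-\tau_0)},\qquad\theta\leq Cd^{-1}r,\qquad|\theta'|\leq Cd^{-2}r\qquad\text{on }[\tau_0,\infty),
\]
and $\tau_1-\tau_0\geq cd$. The first inequality and Lemma~\ref{L:tail}~$(i)$ give $A>0$. For $\tau\geq\tau_1$ we split the convolution in $b$ at $\tau_0$ and find
\[
b\leq Cd^{-2}r\int_\R G(s)e^{|s|}\,ds+\pi G(\tau-\tau_0)+e^{-2\tau}\leq C(d^{-2}+e^{-cd})\,r.
\]
Therefore $e^w\cos\theta\geq e^{r/2}>T$ for large $\kappa$. So $J$ is strictly decreasing on $[\tau_1,\infty)$, and hence positive there.

\smallskip\noindent{\em Step 3: The front.} On $[0,\tau_1]$ we have $q\leq\delta_R$ by \eqref{wlow}. Let $\theta_1:=\theta(\tau_1)\leq C/d$. From \eqref{en} and the concavity of the sine,
\begin{equation}\label{front}
\kappa J^2>2(\sin\theta-\sin\theta_1)-2\delta_R(\theta-\theta_1)\geq\tfrac12(\theta-\theta_1)\qquad\text{on }[0,\tau_1].
\end{equation}
Thus $J>0$ there, and
\begin{equation}\label{len}
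\int_0^{\tau_1}e^w\,d\tau=\int_{\theta_1}^{\pi/2}\frac{d\theta}J\leq C\sqrt\kappa.
\end{equation}
Since $\int_0^1b\leq\pi\|G\|_1+\log2$, Jensen's inequality on $[0,1]$ yields $e^{r(0)}\leq C\sqrt\kappa$.
\end{proof}

\begin{lemma}\label{L:deg}
For $t=1$ and sufficiently large $\kappa$, the set of convex solutions has index $\pm1$.
\end{lemma}

\begin{proof}
By Lemmas~\ref{L:tail}, \ref{L:comp}, and \ref{L:big}, the convex solutions form a compact and relatively open subset of the solution set over $t\in[0,1]$. It suffices to consider $t=0$, where \eqref{AE} is the autonomous system
\[
r'=-\frac2\pi\theta,\qquad\theta'=-e^rJ,\qquad\kappa J'=1-e^r\cos\theta.
\]
The eigenvalues at the origin are the cube roots of $-2/(\pi\kappa)$. So the stable manifold is one-dimensional, and on one of its two orbits $r,\theta,J$ are positive near the origin.

We follow this orbit backwards as long as $J\geq0$ and $\theta\leq\pi/2$. For $t=0$, Steps 2 and 3 above use only the part of the orbit to the right of the point considered, and Step 2 applies with $\tilde r=r$ wherever $r\leq R$. Hence $J$ stays positive. The orbit cannot blow up, since $|r'|\leq1$ and $\kappa J^2\leq2$. By \eqref{len} it cannot stay in this region forever. So it reaches $\theta=\pi/2$, and there is exactly one convex solution.

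The decaying solutions of the variational system are the multiples of $(r',\theta',J')$. As $\theta'(0)\neq0$, only the trivial one satisfies the linearized boundary condition. The solution is therefore nondegenerate.
\end{proof}

\begin{lemma}\label{L:wide}
For convex solutions with $t=1$ and $\kappa\to\infty$, the limits in Theorem~\ref{T2}~$(iii)$ hold. All such solutions are principal if $\kappa$ is sufficiently large.
\end{lemma}

\begin{proof}
{\em Step 1: The limits.} Since $\e\geq e^{-r(0)}$, Lemma~\ref{L:big}, \eqref{par}, and \eqref{Kb} give $c\leq\sigma\leq2$ and $\e\to0$. We have $\sigma K^2=\kappa J^2$. By \eqref{en} and \eqref{front},
\[
0\leq2\sin\theta-\sigma K^2\leq2\theta_1+\pi\delta_R.
\]
The part $\tau\geq\tau_1$ of $\Gamma$ has height $\frac{2\e}\pi\int_{\tau_1}^\infty e^w\sin\theta\,d\tau\leq\e Re^R$. Hence
\[
\lambda=\sqrt\sigma\int_{\theta_1}^{\pi/2}\frac{\sin\theta\,d\theta}{\sqrt{\sigma K^2}}+O(\e),
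\]
and the integrands are uniformly integrable by \eqref{front}. Letting first $\kappa\to\infty$ and then $R\to\infty$, we obtain the stated limits.

\smallskip\noindent{\em Step 2: The limiting equation.} Consider $2\sigma_*u''=1-u^{-2}$ on $[0,\infty)$, with data in the compact set
\[
\mathcal I:=\big\{\big(e^{i\vt},\sqrt{2\cos\vt/\sigma_*}\big):0\leq\vt\leq\pi/2\big\}.
\]
If $u$ lies in the closed first quadrant and $|u|\geq1$, then $u''$ lies in the closed first quadrant. Initially we have $\xi'>0$, except for the datum $(i,0)$, for which $\xi''=1/\sigma_*>0$. It follows that $\xi,\eta,\xi',\eta'$ are nonnegative and nondecreasing, and that $|u|>1$ and $\xi'>0$ for $x>0$. By compactness there is $X>0$ such that $\xi\geq3$ for $x\geq X$ and all data in $\mathcal I$. For the datum $(i,0)$ we also have $\eta\geq1$ and $\eta'>0$ for $x>0$.

\smallskip\noindent{\em Step 3: Continuation of $u$.} Fix $R$. Let $\delta>0$ be small, and let $z_\delta=x_\delta+iy_\delta$ be the point of $\Gamma_+$ at which $\theta=\delta$. By \eqref{len} and Step 1, for large $\kappa$ we have
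\[
-C\leq x_\delta\leq0,\qquad c(\delta)\leq1-y_\delta\leq C\delta.
\]
Moreover, $|v|\leq e^{C_0}$ by Lemma~\ref{L:conf} and \eqref{wlow}. To the left of $z_\delta$ the data on $\Gamma_+$ are within $C\sqrt\delta$ of $(i,0)$. Integrating along vertical segments, which have length at most $C\delta$, we continue $u$ to $\ov D\cap\{x\leq x_\delta\}$ with $|(u,u')-(i,0)|\leq C\sqrt\delta$.

The stream function satisfies $|\psi|\leq\e$ and is constant on $\Gamma$ and on each wall. Near the set $\{x\geq x_\delta\}$, the curve $\Gamma$ has bounded curvature and stays at a distance $c(\delta)$ from the walls. The gradient estimate for harmonic functions gives $|h-1|\leq C(\delta)\e$ for $x\geq x_\delta$.

The set $\ov D\cap\{x_\delta\leq x\leq X\}$ is covered by horizontal segments, of length between $X$ and $X+C$, which start on $\Gamma$ or on the line $x=x_\delta$. The data at their left ends are within $C\sqrt\delta+o(1)$ of $\mathcal I$, and on the wall they are within $C\sqrt\delta$ of $(i,0)$. We choose $\delta$ small and then $\kappa$ large. By Step 2 and continuous dependence, the conditions of Lemma~\ref{L:crit} hold with $M=2$.
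\end{proof}

We can now prove the second main result.

\begin{proof}[Proof of Theorem~\ref{T2}]
We add to $\cH$ two points $0$ and $\infty$, with the neighborhoods given by $\kappa<\delta$ and $\kappa>1/\delta$, respectively. By Proposition~\ref{P:oc} the resulting Hausdorff space is compact. Suppose that it is the disjoint union of closed sets $\cH_0\ni0$ and $\cH_\infty\ni\infty$. Over each compact interval of values of $\kappa$, the set $\cH_\infty$ is compact and relatively open in the solution set. Its fiber is empty for small $\kappa$. For large $\kappa$ the fiber is the set of all convex solutions, by Lemmas~\ref{L:big} and \ref{L:wide}, and it has index $\pm1$ by Lemma~\ref{L:deg}. This contradicts the invariance of the index.

If two disjoint closed subsets of a compact Hausdorff space cannot be separated in this way, then the complement of their union contains a connected set whose closure meets both \cite{Al}. We obtain a connected set $\mathcal C\subset\cH$ on which $\kappa$ takes all positive values. Assertion $(i)$ follows from Propositions~\ref{P:up} and \ref{P:low}, and $(iii)$ from Lemma~\ref{L:wide}.

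If $\kappa\to0$, then $\sigma\to0$ by \eqref{par}, and $\lambda\to1/2$ by $(i)$. Define $z_0$ on $S$ by
\[
z_0(0)=0,\qquad z_0'=\frac2\pi\,\frac{\e\sin\zeta+\lambda}{\cos\zeta}.
\]
It maps $i\R$ onto the curve \eqref{STf}, and $\re z_0(i\tau)=-\frac{2\e}\pi\log\cosh\tau$. Integrating $q=\sin\vt+\sigma K_\ell$ along $\Gamma$ gives
\[
|\re(z-z_0)(i\tau)|=\sigma|K(\tau)-K(0)|\leq\sqrt{2\sigma}.
\]
The function $z-z_0$ has a bounded derivative, and it is real on $(0,\pi/2)$ and on the line $\re\zeta=\pi/2$. After reflection across this line, the Phragm\'en--Lindel\"of principle gives $|\re(z-z_0)|\leq\sqrt{2\sigma}$ on the doubled strip. By the $L_2$-boundedness of harmonic conjugation, $\im(z-z_0)(i\tau)\to0$ in $L_{2,\rm loc}(\R)$. Since $\im z(i\tau)$ is monotone and the limit is continuous, the convergence is locally uniform. This proves $(ii)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C1}]
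The continuous function $\lambda$ tends to $1/2$ and to $1$ at the two ends of $\mathcal C$. Together with Theorem~\ref{T1} this gives $(a)$. The bound on the speed follows from \eqref{phys} and $\lambda>1/2$. The continuous function $\sigma\mu_+/(\lambda\mu_++(1-\lambda)\mu_-)$ tends to $0$ and to $\sigma_*$ at the two ends of $\mathcal C$, so it takes the value $\gamma/|\Theta|$. It is comparable to $\sigma$, and $\sigma\leq2$. Proposition~\ref{PE} and Theorem~\ref{T2}~$(i)$ complete the proof.
\end{proof}

\end{document}
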